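# Uniqueness of the excited states of the Schrödinger–Newton equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\le5$ and for every $n\ge0$, the Schrödinger–Newton (Choquard–Pekar) equation has exactly one spherically symmetric bound state with $n$ nodes, up to scaling and phase. For $d=3,4,5$ this state is radially nondegenerate, has radial Morse index $n+1$, and generates the unique optimizer of a sharp eigenvalue inequality. For $d=3$ the levels increase strictly with $n$ and obey a Rydberg law, whose constant is given by the first zero of $\mathrm{Ai}'$.

## 1. Introduction

Consider the system $i\Psi_t+\Delta\Psi+V\Psi=0$, $-\Delta V=|\Psi|^2$ in $\mathbb R^d$. For $\Psi=e^{i\omega t}u(|x|)$ and $W=V-\omega$ it becomes the case $\ell=0$ of

$$
u''+\frac{d-1}{r}u'+\Big(W-\frac{L}{r^2}\Big)u=0,\qquad W''+\frac{d-1}{r}W'=-u^2,\qquad L=\ell(\ell+d-2).\tag{1}
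$$

Integers $\ell\ge1$ describe odd states ($d=1$, $\ell=1$), vortices ($d=2$) and $\ell$-boson stars ($d=3$).

A solution is *regular* if $\tilde u=r^{-\ell}u$ and $W$ are $C^2$ up to $r=0$, with vanishing first derivatives there. Its *data* are $(\tilde u(0),W(0))$. A *bound state* is a regular solution on $[0,\infty)$ with $0\ne u\in L^2(r^{d-1}dr)$. A *node* is a zero of $u$ in $(0,\infty)$. The system is invariant under $u\mapsto-u$ and under the scaling

$$
(u,W)(r)\mapsto\lambda^2(u,W)(\lambda r).\tag{2}
$$

### Previous results

**Ground states.** Lieb [13] proved uniqueness of the minimizer for $d=3$. Choquard, Stubbe and Vuffray [3] proved uniqueness of the positive radial solution in every dimension. For $d=3$, Ma and Zhao [15] classified all positive solutions, and Lenzmann [12] and Wei and Winter [22] proved nondegeneracy. Fan, Li and Zhang [6] recently obtained uniqueness and nondegeneracy for general Riesz potentials and subcritical powers $p\ge2$; see also [23]. All these results concern positive solutions.

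**Excited states.** Lions [14] found infinitely many radial solutions for $d=3$. Moroz, Penrose and Tod [16] found numerically a sequence of states indexed by the number of nodes. Existence for each $n$ was proved by Tod and Moroz [21] for $d=3$ and by Stubbe and Vuffray [19] for $d=1,2$. For $\ell$-boson stars see [2] and its references.

The physics literature speaks of "the" $n$-th excited state [1, 7, 8]. To my knowledge, neither its uniqueness nor its nondegeneracy had been proved for any $n\ge1$. For the local equation $\Delta u-u+|u|^{p-1}u=0$, the corresponding conjecture of Berestycki and Lions was settled for $d\ge3$ by Tang [20], after computer-assisted work of Cohen, Li and Schlag [5]. Those theorems do not apply to the system (1).

### New results

**Theorem 1.** *Let $1\le d\le4$ and $\ell\in\mathbb N_0$, or let $d=5$ and $\ell=0$. For each $n\ge0$, system (1) has exactly one bound state with $n$ nodes, up to sign and the scaling (2), and there are no other bound states. If these states are normalized to have data $(a_n,1)$ with $a_n>0$, then $a_0>a_1>a_2>\cdots$.*

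For $d=3,4,5$, consider the Choquard equation

$$
-\Delta u+u=Vu,\qquad V=(-\Delta)^{-1}|u|^2,\qquad u\in H^1(\mathbb R^d).\tag{3}
$$

Its solutions are smooth by elliptic regularity. A radial solution is real up to a constant phase, since its real and imaginary parts are regular solutions of the same linear ODE. Real nonzero radial solutions correspond, through $W=V-1$, to bound states with $\ell=0$ and $W(\infty)=-1$. By Lemma 4 below, every bound state in these dimensions has $-\infty<W(\infty)<0$.

Theorem 1 therefore says that **the nonzero radial solutions of (3) are exactly $e^{i\theta}u_n$, $n=0,1,2,\dots$, where $u_n$ has $n$ nodes.** For $d\ge6$, equation (3) has no nonzero solution of finite energy [17]. The classification of radial solutions is thus complete in all dimensions. We write $V_n=(-\Delta)^{-1}u_n^2$.

**Theorem 2.** *Let $d\in\{3,4,5\}$ and $n\ge0$.*

*(a) Let $V\in\dot H^1(\mathbb R^d)$ be real and radial. If $-\Delta-V$ has at least $n+1$ eigenvalues $\le-1$ on radial functions, then $\|\nabla V\|_2\ge\|\nabla V_n\|_2$, with equality only for $V=V_n$.*

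*(b) The sequences $\|\nabla V_n\|_2$ and $\|u_n\|_2$ are strictly increasing.*

*(c) On radial functions, the linearized operator*
$$\mathcal L_nf=-\Delta f+f-V_nf-2u_n(-\Delta)^{-1}(u_nf)$$
*has trivial kernel and exactly $n+1$ negative eigenvalues, counted with multiplicity.*

**Theorem 3.** *Let $-\alpha=-1.01879\ldots$ be the largest zero of $\mathrm{Ai}'$. The numbers $\varepsilon$ for which*
$$-\tfrac12\Delta\Psi-\big(|x|^{-1}*|\Psi|^2\big)\Psi=\varepsilon\Psi,\qquad\|\Psi\|_2=1,$$
*has a radial solution $\Psi\in H^1(\mathbb R^3)$ form a sequence $\varepsilon_0<\varepsilon_1<\dots<0$. The solution for $\varepsilon_n$ is unique up to phase and has $n$ nodes. As $n\to\infty$,*
$$\varepsilon_n=-\frac{8\alpha^3}{9\pi^2}\,\frac1{\big(n+O(\log n)\big)^2},\qquad\frac{8\alpha^3}{9\pi^2}=0.0952\ldots$$

An $n^{-2}$ law was observed numerically in [1, 7]. Karasev and Pereskokov [9] constructed semiclassical asymptotic solutions and derived a quantization rule for them. I claim no priority for the formal law. Theorem 3 proves it for the exact levels and shows that these exhaust the radial spectrum.

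### Method

As in the work of Coffman [4] and Kwong [11], we compare the derivative of the solution with respect to the shooting parameter with the generator of the scaling. Here the linearized system has order four, and the comparison argument used for ground states in [3] fails at the first node.

The new step is Lemma 5. The scaling symmetry and a conserved symplectic form reduce the linearized system to one second-order equation, whose coefficients are regular across all nodes. For $d\le4$ its potential has a sign, which gives the transversality needed for uniqueness. Dimension five requires an additional a priori estimate.

## 2. The initial value problem

Through Section 5, $d$ and $\ell$ are as in Theorem 1. Put
$$N=r^{d-1},\qquad\rho=Nu^2,\qquad m(r)=\int_0^r\rho=-NW'.$$

The Volterra form of the equations for $(\tilde u,W)$ gives existence, uniqueness and $C^1$ dependence on the data. A solution continues as long as $u$ or $W$ stays bounded. If $u\not\equiv0$, its nodes are simple and $W$ is strictly decreasing. Also $Nuu'\to0$ as $r\to0$, and

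$$(Nuu')'=Nu'^2+N(Lr^{-2}-W)u^2.\tag{4}$$

The generator of (2) is
$$\phi_0=2u+ru',\qquad\psi_0=2W+rW'.$$
Define
$$E=-N(u\phi_0'-u'\phi_0)=N\big[ru'^2+r(W-Lr^{-2})u^2+(d-2)uu'\big].$$
Then $E(0)=0$, and (1) gives

$$E'=\rho\psi_0,\qquad N\psi_0'=-\big(r\rho+(4-d)m\big).\tag{5}$$

We also have the Pohozaev identity

$$E+\tfrac12rNW'^2-2mW=\frac{6-d}{2}\int_0^rNW'^2,\tag{6}$$

which is checked by differentiation. In particular, at any $r>0$,

$$r|W'|\le4W\quad\Longrightarrow\quad E\ge\frac{6-d}2\int_0^rNW'^2>0.\tag{7}$$

**Lemma 4.** *A regular solution with $u\not\equiv0$ is of exactly one of the following types.*

1. ***Escaping:*** *$W<0$ and $uu'>0$ at some point. Then $|u|$ increases from that point on.*
2. ***Decaying:*** *$W$ takes negative values, and $uu'\le0$ wherever $W<0$. Then the solution is global, $W(0)>0$, and all nodes lie in $\{W>0\}$. As $r\to\infty$, $u$ and $u'$ decay exponentially, and $|W|+r|W'|+|u'/u|=O(r)$.*
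3. ***Oscillating:*** *$W>0$ everywhere. Then the solution is global, has infinitely many nodes, and $u\notin L^2(N\,dr)$.*

*In particular, the bound states are exactly the decaying solutions.*

*Proof.* Since $W$ strictly decreases, the three cases are exhaustive. The assertion in case 1 follows from (4).

*Case 2.* Here $u$ is bounded, so the solution is global. If $W(0)\le0$, or if $W\le0$ at a node, then (4) shows that the solution is escaping.

For large $r$ we may assume $u>0$, $u'\le0$ and $W\le-\mu^2$ with $\mu>0$. Then $u''\ge\mu^2u$. If $u'+\mu u$ were positive at such a point, it would grow exponentially, which is impossible. So $u$ decays exponentially, and by convexity so does $u'$. Hence $m$ is bounded and $|W|+r|W'|=O(r)$.

The function $v=-u'/u$ satisfies $v'\ge v^2/2-Cr$ for large $r$. For a sufficiently large constant $C_1$, the inequality $v\ge C_1r$ would persist once it held. It would give $v'\ge v^2/4$ and blow-up at a finite radius. Thus $v=O(r)$.

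*Case 3.* Here $W$ is bounded, so the solution is global. Since $W(r)\ge m(r)\int_r^\infty s^{1-d}ds$, we have $d\ge3$ and $r|W'|\le(d-2)W$. By (7), $E\ge c>0$ on $[1,\infty)$.

If $u\in L^2(N\,dr)$, then $\int_1^\infty Nu'^2<\infty$, since otherwise (4) makes $u^2$ eventually increasing. This gives $\int_1^\infty E\,dr/r<\infty$, a contradiction.

Suppose finally that $u\ne0$ for large $r$. Then $z=-ru'/u$ satisfies
$$z'=E/\rho>0,\qquad rz'=z^2-(d-2)z+r^2W-L.$$
Since $z$ cannot blow up at a finite radius, it is bounded for large $r$. Hence $\int_R^{2R}E/\rho\le C$ and $\int_R^{2R}rW\le C$ for large $R$. Monotonicity of $W$ gives $W\le Cr^{-2}$, and so $m=N|W'|\le Cr^{d-4}$. By the Cauchy–Schwarz inequality,
$$cR^2\le\Big(\int_R^{2R}\sqrt E\Big)^2\le m(2R)\int_R^{2R}\frac E\rho\le CR^{d-4}.$$
This is impossible for $d<6$. ∎

## 3. Reduction of the linearized system

Fix a bound state with data $(a,1)$, $a>0$. Let $(\phi,\psi)=\partial_a(u,W)$, so that $r^{-\ell}\phi\to1$ as $r\to0$ and $\psi(0)=0$. Both $(\phi,\psi)$ and $(\phi_0,\psi_0)$ solve

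$$(N\phi')'+N(W-Lr^{-2})\phi=-Nu\psi,\qquad(N\psi')'=-2Nu\phi.\tag{8}$$

Define
$$j=N(u\phi'-u'\phi),\qquad Z=-E\psi-j\psi_0.$$
Then $j(0)=0$ and $j'=-\rho\psi$.

**Lemma 5.** *Wherever $E\ne0$,*

$$\Big(\frac jE\Big)'=\frac{\rho Z}{E^2},\qquad\qquad\Big(\frac{NZ'}{E^2}\Big)'=\frac{2\rho\,\big(r\rho+(4-d)m\big)}{E^3}\,Z.\tag{9}$$

*Moreover, $j/E\to0$ as $r\to0$, and $Z>0$, $Z'>0$ for small $r>0$.*

*Proof.* The first identity follows from $j'=-\rho\psi$ and $E'=\rho\psi_0$. The same formulas give $j'/E'=-\psi/\psi_0\to0$ at the origin, so $j/E\to0$. They also give
$$Z'=-E\psi'-j\psi_0'.$$

Put
$$\Omega=N(\psi_0\psi'-\psi_0'\psi),\qquad\Omega_1=N(\phi_0\phi'-\phi_0'\phi).$$
Both vanish at the origin. By (8),
$$\Omega'=-2Nu(\psi_0\phi-\psi\phi_0)=-2\Omega_1',$$
so $\Omega=-2\Omega_1$. Directly from the definitions,
$$E\phi+j\phi_0=u\Omega_1,\qquad N(\psi_0Z'-\psi_0'Z)=-E\Omega.$$
Differentiating $NZ'$ and using (8), we obtain

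$$(NZ')'=-\rho\Omega+2Nu(E\phi+j\phi_0)=-2\rho\Omega.\tag{10}$$

Therefore
$$E(NZ')'=2\rho N(\psi_0Z'-\psi_0'Z)=2E'NZ'-2\rho N\psi_0'Z.$$
Together with (5), this is the second identity in (9).

Near the origin, $\Omega'=-(4a+o(1))Nr^{2\ell}$, so $\Omega<0$. Since $Z$ and $NZ'$ vanish at the origin, (10) gives $Z'>0$ and $Z>0$ for small $r$. ∎

**Proposition 6.** *If the bound state has at least one node, then $E>0$ and $Z>0$ on $(0,\infty)$, and $r^3Z$ is nondecreasing.*

*Proof for $d\le4$.* By (5), $\psi_0$ decreases strictly from $\psi_0(0)=2$, and it is eventually negative. So $E$ first increases and then decreases. Since $E(0)=E(\infty)=0$, we get $E>0$.

By (9), $NZ'/E^2$ is nondecreasing as long as $Z>0$. It is positive for small $r$. Hence $Z'>0$ and $Z>0$ on all of $(0,\infty)$. ∎

The case $d=5$ is proved in Section 4. We first derive the transversality statement.

**Proposition 7.** *For every bound state, the limit $j_\infty=\lim_{r\to\infty}j(r)$ exists and lies in $(0,\infty]$.*

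*Proof.* Away from the nodes, $h=\phi/u$ satisfies

$$h'=j/\rho,\qquad j'=-\rho\psi,\qquad(N\psi')'=-2\rho h.\tag{11}$$

If there is no node, then $h(0)=1/a>0$ and (11) imply that $h>0$, $\psi<0$ and $j'>0$ on $(0,\infty)$. This proves the claim in that case.

Otherwise, Proposition 6 and Lemma 5 give $j>0$ on $(0,\infty)$. So $h$ increases beyond the last node. As $\rho$ is integrable, (11) gives $N\psi'\le C$, and hence $\psi\le Cr$, for large $r$. Thus $j-C\int_r^\infty s\rho(s)\,ds$ is eventually nondecreasing. It follows that $j_\infty\in[0,\infty]$ exists and that, for large $r$,
$$0<j(r)\le j_\infty+C\int_r^\infty s\rho(s)\,ds.$$

Suppose $j_\infty=0$. Then $j$ decays exponentially, and there are arbitrarily large $r$ with $j'(r)<0$, that is, $\psi(r)>0$. At these points $Z\le j|\psi_0|$ is exponentially small. This contradicts the bound $Z\ge cr^{-3}$ from Proposition 6. ∎

## 4. Proof of Proposition 6 in dimension five

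Let $d=5$ and $\ell=0$, and suppose that the bound state has a node. We write a dot for $r\,d/dr$ and set
$$A=r^2W,\qquad B=-r^3W'=\frac mr,\qquad G=3A-B,\qquad K=rE,\qquad I=\int_0^r\frac{m(s)^2}{s^4}\,ds.$$
Here $\rho=r^4u^2$. Equations (1), (5) and (6) give

$$\dot A=2A-B,\qquad\dot B=\rho-B,\qquad\dot G=2G-\rho,\qquad\dot K=K+\rho\dot A,\tag{12}$$

$$K=\tfrac12rI+2AB-\tfrac12B^2=\big(r^3u'+\tfrac32r^2u\big)^2+\big(A-\tfrac94\big)\rho.\tag{13}$$

Moreover,

$$r^{-2}G=3W+rW'=3-\int_0^rs\,u(s)^2\,ds.\tag{14}$$

So $G$ has a unique positive zero $r_2$. It is positive before $r_2$ and negative afterwards. On $(0,r_2]$ we have $W>0$, and $E>0$ by (7). On $[r_2,\infty)$ we have $\psi_0=\frac23r^{-2}G+\frac13rW'<0$, so $E$ decreases strictly to zero. Thus $E>0$ on $(0,\infty)$.

Put $r_1=18/5$.

**Step 1: $|u|\le1$ on $[0,r_2]$.** The function $u-W$ satisfies $\Delta(u-W)=u(u-W)$. If $a\ge1$, it stays nonnegative up to the first node. Then $W\le0$ at that node, contrary to Lemma 4. So $a<1$. The claim now follows from the Sonin-type inequality
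$$\Big(u^2+\frac{u'^2}W\Big)'=-\frac{u'^2(8W+rW')}{rW^2}\le0\qquad\text{on }(0,r_2].$$

**Step 2: $r\rho\ge m$ on $(0,r_1]$.** Let $y=r^2u$ and $w=r^{-1}\sin r-\cos r$. Then $\rho=y^2$ and
$$y''+(W-2r^{-2})y=0,\qquad w''+(1-2r^{-2})w=0.$$
Put $r_*=23\pi/20>r_1$. On $(0,r_*]$ we have $w>0$. Since $(wy'-w'y)'=(1-W)wy$, the quotient $y/w$ is positive and nondecreasing there. It therefore suffices to show that
$$f(r):=rw^2-\int_0^rw^2=\frac{2\sin^2r}{r}-\frac54\sin2r+\frac r2\cos2r$$
is nonnegative on $(0,r_*]$.

We have $f(0)=0$ and $f'=2rww'$. The function $w$ is convex and increasing on $(0,\sqrt2]$, and concave on $[\sqrt2,r_*]$. So $f'$ changes sign at most once, from positive to negative. Finally, $f(r_*)>0$, because $2r_*=2\pi+3\pi/10$ and $\tan(3\pi/10)<7/5<2r_*/5$.

**Step 3: the following three inequalities never hold simultaneously:**

$$A>\tfrac94,\qquad\dot A>0,\qquad\Theta:=K-G\big(A-\tfrac94\big)<0.\tag{15}$$

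Where (15) holds, (13) gives $\rho<G$. By (12) and (13),
$$\ddot A=A+G-\rho>0,\qquad\dot\Theta=2\Theta-\big[K-\rho(A-\tfrac94)\big]-(G-\rho)\dot A<0.$$
So (15) would persist for all larger $r$. Then $W>0$ everywhere, which is impossible for a bound state.

**Step 4: $K>A^2$ whenever $r_1\le r\le r_2$.** By (13),
$$9(K-A^2)=\tfrac92rI+4GB+\tfrac12B^2-G^2.$$
Suppose that $K\le A^2$ at some $r\in[r_1,r_2]$. At this point,

$$G^2\ge\frac{4Gm}r+\frac92rI.\tag{16}$$

Since $G\ge0$, this gives $G>4B$. Hence $G/3<A<5G/12$ and $\dot A>0$. If $G>81/8$, then $A>9/4$ and
$$\Theta\le\tfrac94G-A(G-A)\le\tfrac94G-\tfrac29G^2<0,$$
contrary to Step 3. Therefore

$$G\le\frac{81}8,\qquad\frac G{r^2}<\frac45,\qquad W=\frac A{r^2}<\frac13.\tag{17}$$

By (14), $\int_0^rsu^2\,ds>11/5$. Using $u^2\le1$, we get
$$m=8\int_0^rsu^2\,ds+\int_0^r(s^3-8)su^2\,ds>\frac{88}5-\int_0^2(8-s^3)s\,ds=8.$$
Next, $m(s)\le s^5/5$ for $s\le r$. Splitting the integral at $5/3$ and using the Cauchy–Schwarz inequality,
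$$\frac23<1-W=\int_0^r\frac{m(s)}{s^4}\,ds\le\frac5{18}+\Big(\frac{9I}{125}\Big)^{1/2}.$$
Hence $I>6125/2916>2$. Now (16) gives
$$G^2>\frac{32G}r+9r\ge2\sqrt{288\,G}.$$
So $G^3>1152>(81/8)^3$, contradicting (17).

**Step 5: conclusion.** By Step 2 and Lemma 5, $Z>0$ and $Z'>0$ on $(0,r_1]$. As long as $Z>0$, equation (9) shows that $\sigma=-rZ'/Z$ satisfies
$$\dot\sigma=F(r,\sigma):=\sigma^2-3\sigma+\frac{2\rho}K\big[(2A-B)\sigma+B-\rho\big],\qquad\sigma(r_1)<0.$$
For $r_1\le r\le r_2$, Step 4 gives
$$F(r,1)=-2+\frac{2\rho(2A-\rho)}K\le-2+\frac{2A^2}K<0.$$
So $\sigma<1$ on this interval, which may be empty. For $r\ge r_2$,
$$F(r,3)=\frac{2\rho(2G-\rho)}K\le0.$$
By ODE comparison, $\sigma\le3$ as long as $Z>0$. Thus $r^3Z$ is nondecreasing, and $Z$ cannot vanish. ∎

## 5. Proof of Theorem 1

For $a>0$, let $\nu(a)\in\mathbb N_0\cup\{\infty\}$ be the number of nodes of the maximal solution with data $(a,1)$.

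**Lemma 8.** *If the data $(a,1)$ give a bound state with $n$ nodes, then $\nu(a+\epsilon)=n$ and $\nu(a-\epsilon)=n+1$ for all small $\epsilon>0$.*

*Proof.* Multiply the first component of every solution in the family by $(-1)^n$, so that $u>0$ near infinity. This does not change $j$, $E$ or $\psi$. For $c\in\mathbb R$, put
$$(\phi^c,\psi^c)=(\phi,\psi)+c(\phi_0,\psi_0),\qquad h^c=\phi^c/u,\qquad j^c=j-cE.$$
These functions satisfy (11). By Proposition 7, $j^c\ge\delta>0$ for large $r$, so $h^c\to+\infty$. Since $|u'/u|=O(r)$, there is $\delta_1>0$ such that for large $r$
$$\rho(r)h^c(r)\ge\delta\int_{r-1/r}^r\frac{\rho(r)}{\rho(s)}\,ds\ge\frac{\delta_1}r.$$
Hence $N(\psi^c)'\to-\infty$ for every $c$.

Taking $c=0$ shows that $\psi$ is bounded above. Also, $\psi_0\le2W$ is eventually less than a negative constant. We can therefore fix $c$, and then $R$, such that

$$W<0,\qquad\phi^c>0,\qquad j^c>0,\qquad\psi^c<0,\qquad(\psi^c)'<0\qquad\text{at }r=R.\tag{18}$$

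Let $(u_\epsilon,W_\epsilon)$ be the solution with parameter $a+\epsilon$, rescaled by (2) with $\lambda=1+c\epsilon$. Its derivative at $\epsilon=0$ is $(\phi^c,\psi^c)$. For small $|\epsilon|$ it has exactly $n$ nodes in $(0,R]$, and $W_\epsilon(R)<0$.

Beyond $R$ we use the no-crossing argument of [3]. For two solutions $(u_\pm,W_\pm)$, put $J=N(u_-u_+'-u_-'u_+)$. Then
$$\Big(\frac{u_+}{u_-}\Big)'=\frac J{Nu_-^2},\qquad J'=N(W_--W_+)u_-u_+,\qquad\big(N(W_--W_+)'\big)'=N(u_+^2-u_-^2).$$
Suppose that at $R$

$$u_+>u_->0,\qquad J>0,\qquad W_+<W_-,\qquad W_+'<W_-'.\tag{19}$$

Then (19) persists, and $J$ increases, as long as both solutions exist and $u_->0$. In particular, the two solutions cannot both be bound states, because then $J\to0$.

For small $\epsilon>0$, (18) gives (19) with $u_-=u$ and $u_+=u_\epsilon$. So $u_\epsilon$ has no node beyond $R$.

For small $\epsilon<0$, (18) gives (19) with $u_-=u_\epsilon$ and $u_+=u$. If $u_\epsilon$ had no node beyond $R$, then $0<u_\epsilon<u$ there. It would then be a bound state, which is impossible. So $u_\epsilon$ has a node beyond $R$. Since $W_\epsilon<0$ at that node, (4) shows that there is no further node. ∎

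Fix $k\ge1$ and put $\nu_k=\min(\nu,k)$. By Lemma 4, continuous dependence and simplicity of the nodes, $\nu_k$ is locally constant at escaping and at oscillating parameters. By Lemma 8, it is also locally constant at bound states with at least $k$ nodes. At a bound state with $n<k$ nodes, it has an isolated jump from $n+1$ down to $n$. Hence $\nu_k$ is a nonincreasing step function. Its jumps have size one and occur exactly at the bound states with fewer than $k$ nodes.

As $a\to0$, $u/a$ converges locally to the regular Bessel solution of the first equation in (1) with $W\equiv1$. So $\nu_k(a)=k$ for small $a$.

For large $a$, the scaling (2) transforms the data $(a,1)$ into $(1,b)$ with $b$ small. By (4), the solution with data $(1,0)$ is escaping and has no node. This property is open, so $\nu_k(a)=0$ for large $a$.

Consequently $\nu_k$ has exactly $k$ jumps $a_0>\dots>a_{k-1}$, and $a_n$ is the only parameter that gives a bound state with $n$ nodes. Here $k$ is arbitrary. By Lemma 4, every bound state has finitely many nodes and $W(0)>0$, so it is equivalent to one of these. ∎

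## 6. Proof of Theorem 2

Let $H$ be the space of real radial $H^1$ functions, with $(f,g)_H=\int(\nabla f\cdot\nabla g+fg)$. For radial $V\in\dot H^1\subset L^{2d/(d-2)}$, define $T_V$ by $(f,T_Vg)_H=\int Vfg$.

Since $2<\frac{4d}{d+2}<\frac{2d}{d-2}$, the embedding $H\subset L^{4d/(d+2)}$ is compact [18]. So $T_V$ is compact, and $\{f^2:\|f\|_H\le1\}$ is relatively compact in $L^{2d/(d+2)}$. Hence weak convergence of $V$ in $\dot H^1$ implies norm convergence of $T_V$. Put
$$\kappa_n(V)=\sup_{\dim S=n+1}\ \inf_{f\in S,\ \|f\|_H=1}\int Vf^2.$$
By the min-max principle, the hypothesis of (a) means $\kappa_n(V)\ge1$.

The nonzero eigenvalues of $T_V$ are simple. Indeed, for two eigenfunctions $f,g$ with the same eigenvalue, the Wronskian $N(fg'-f'g)$ is constant and integrable on $(0,\infty)$, hence zero. So wherever $\kappa_n>0$, it is smooth and the usual perturbation formulas [10] apply.

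**Proof of (a).** The function $\kappa_n$ is positively homogeneous and attains a positive maximum on the unit ball of $\dot H^1_{\rm rad}$. Multiply any maximizer by a constant to obtain $V$ with $\kappa_n(V)=1$, and let $T_Vf=f\ne0$. The Lagrange multiplier rule gives
$$\int f^2\chi=\mu\int\nabla V\cdot\nabla\chi\qquad\text{for all radial }\chi\in\dot H^1.$$
Taking $\chi=V$ shows $\mu>0$. Hence $u=f/\sqrt\mu$ solves (3) with potential $V$.

On radial functions, $-\Delta+1-V$ has exactly $n$ negative eigenvalues, followed by the eigenvalue $0$. By Sturm's oscillation theorem, $u$ has $n$ nodes. Theorem 1 gives $V=V_n$. We have proved

$$\kappa_n(V)\le\frac{\|\nabla V\|_2}{\|\nabla V_n\|_2}\tag{20}$$

for all radial $V\in\dot H^1$, with equality exactly for nonnegative multiples of $V_n$. This implies (a).

**Proof of (b).** Simplicity gives $\kappa_n(V_{n+1})>\kappa_{n+1}(V_{n+1})=1$. So $\|\nabla V_{n+1}\|_2>\|\nabla V_n\|_2$ by (20). Testing (3) with $u_n$, and letting $r\to\infty$ in (6), we obtain

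$$\|u_n\|_H^2=\|\nabla V_n\|_2^2,\qquad\|u_n\|_2^2=\frac{6-d}4\|\nabla V_n\|_2^2.\tag{21}$$

This proves (b).

**Proof of (c).** Write $u=u_n$ and $V=V_n$. For $f\in H$ put $\chi=2(-\Delta)^{-1}(uf)$.

Suppose $\mathcal L_nf=0$. After rescaling to $W(0)=1$, the pair $(f,\chi)$ is a regular solution of (8). Such a solution is determined by its value at the origin, so
$$(f,\chi)=c_1(\phi,\psi)+c_2(\phi_0,\psi_0).$$
The function $N(uf'-u'f)=c_1j-c_2E$ is integrable, so $c_1=0$ by Proposition 7. At infinity $\chi\to0$, while $\psi_0\to2W(\infty)<0$. Hence $c_2=0$, and the kernel is trivial.

Now let $Q$ be the quadratic form of $\mathcal L_n$. Put
$$q(f,g)=(f,(1-T_V)g)_H,\qquad H_0=\Big\{f\in H:(f,u)_H=\int Vuf=0\Big\}.$$
Since $\mathcal L_nu=-2Vu$, we have $Q(u)<0$, and $H_0$ is $Q$-orthogonal to $u$. It remains to show that $Q$ has index $n$ on $H_0$. On this space $1-T_V$ is invertible and $q$ has index $n$. As $Q(f)\le q(f,f)$, the index of $Q$ is at least $n$.

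For $f\in H_0$ we have $\int\nabla V\cdot\nabla\chi=\int u^2\chi=0$. Thus $g=(1-T_V)^{-1}T_\chi u\in H_0$ is well defined and depends linearly on $f$. Second-order perturbation theory gives
$$\kappa_n(V+t\chi)=1+t^2\,\frac{q(g,g)}{\|u\|_H^2}+O(t^3).$$
Comparing with (20) and using (21), we get $q(g,g)\le\frac12\|\nabla\chi\|_2^2$. Since $q(f,g)=\int u\chi f$, it follows that
$$Q(f)=q(f,f)-2\int u\chi f+\tfrac12\|\nabla\chi\|_2^2\ge q(f-g,f-g).$$
So $f\mapsto f-g$ maps any $Q$-negative subspace of $H_0$ injectively onto a $q$-negative subspace. The index of $Q$ on $H_0$ is therefore at most $n$. ∎

## 7. Proof of Theorem 3

Let $d=3$. Put $D(V)=\int_0^\infty r^2V'^2\,dr$, $D_n=D(V_n)$ and $m_n=\int_0^\infty r^2u_n^2\,dr$. By (21), $m_n=\frac34D_n$.

After removing the phase, a radial solution $\Psi$ gives the bound state $u=\sqrt{8\pi}\,\Psi$, $W=2|x|^{-1}*\Psi^2+2\varepsilon$. By Theorem 1, the solutions are therefore
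$$\Psi=e^{i\theta}(8\pi)^{-1/2}\lambda^2u_n(\lambda x),\qquad\varepsilon=-\lambda^2/2.$$
The normalization gives $\lambda=2/m_n$, so $\varepsilon_n=-2/m_n^2$. This sequence is strictly increasing by Theorem 2(b). It remains to prove

$$\gamma D_n=\pi n+O(\log n),\qquad\gamma:=\tfrac12\alpha^{3/2}.\tag{22}$$

### A sharp inequality for the phase integral

For $x\ge-\alpha$, let $v(x)=-\mathrm{Ai}'(x)/\mathrm{Ai}(x)$. Then $v(-\alpha)=0$, $v\sim\sqrt x$ at infinity, and
$$v'=v^2-x=\mathrm{Ai}(x)^{-2}\int_x^\infty\mathrm{Ai}^2>0.$$
Define $V_*(r)=1/r$ for $r\ge1$. On $(0,1]$ define $V_*$ parametrically by
$$r=\frac{\mathrm{Ai}(x)^2}{\mathrm{Ai}(-\alpha)^2},\qquad V_*=1+\frac{v(x)^2}\alpha.$$
Since $dr/dx=-2vr$, we have $-rV_*'(r)=v'(x)/\alpha$, which equals $1$ at $r=1$. Thus $V_*$ is a decreasing $C^1$ bijection of $(0,\infty)$. Also $V_*(r)=O(\log(1/r))$ as $r\to0$.

Define $p$ and $\Phi$ on $(0,\infty)$ by
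$$p(V_*(r))=-rV_*'(r),\qquad\Phi(t)=\gamma p(t)^2+\sqrt{(t-1)_+}.$$
We claim that $\Phi'=2\gamma p$. For $t\le1$ this holds because $p(t)=t$. For $t=1+v^2/\alpha$ we have $p=v'/\alpha$ and $v''=2vv'-1$, so
$$\frac{d\Phi}{dx}=2\gamma p\,\frac{dt}{dx}+v'\big(\alpha^{-1/2}-2\gamma\alpha^{-2}\big)=2\gamma p\,\frac{dt}{dx}.$$
Consequently every positive $C^1$ function $V$ satisfies
$$\gamma r^2V'^2-\sqrt{(V-1)_+}+\big(r\Phi(V)\big)'=\gamma\big(rV'+p(V)\big)^2.$$
For $V=V_n$ and for $V=V_*$, the function $r\Phi(V)$ tends to zero at $0$ and at $\infty$. Integration gives

$$\int_0^\infty\sqrt{(V_n-1)_+}\,dr\le\gamma D_n,\qquad\int_0^1\sqrt{V_*-1}\,dr=\gamma D(V_*)<\infty.\tag{23}$$

### Counting nodes

Suppose $w''+Ww=0$ and $k$ is a positive $C^1$ function. The Prüfer angle, defined by $\tan\vartheta=kw/w'$, satisfies

$$\vartheta'=k\cos^2\vartheta+\frac Wk\sin^2\vartheta+\frac{k'}{2k}\sin2\vartheta.\tag{24}$$

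**Lower bound for $D_n$.** Take $w=ru_n$ and $W=V_n-1$, and let $R$ be the zero of $W$. All $n$ nodes lie in $(0,R)$. With $k=(W+R^{-2})^{1/2}$ on $[0,R]$, formulas (23) and (24) give
$$\pi n\le\gamma D_n+1+\tfrac14\log\big(1+R^2W(0)\big).$$
Newton's formula gives $1=V_n(R)\le m_n/R$, so $R\le D_n$. By (21),
$$V_n(0)=\int_0^\infty ru_n^2\,dr=-\int_0^\infty r^2u_nu_n'\,dr\le\tfrac12D_n.$$
Therefore

$$\pi n\le\gamma D_n+1+\tfrac14\log(1+D_n^3).\tag{25}$$

**Upper bound for $D_n$.** For large $R$, let $V^R(r)=V_*(r/R)$, so that $D(V^R)=RD(V_*)$. On $[1,R-1]$, take $W=V^R-1$, $k=\sqrt W$, and a nonzero solution $w$ with $w(1)=0$ and $\vartheta(1)=0$. By (23), (24) and the behaviour of $V_*$ at $0$ and at $1$,
$$\vartheta(R-1)\ge\int_1^{R-1}k\,dr-\frac12\log\frac{k(1)}{k(R-1)}\ge\gamma RD(V_*)-C\log R.$$

Choose $R$ so that $\gamma RD(V_*)=\pi(n+1)+C_1\log n$, with $C_1$ a large constant. For large $n$, the function $w$ then has at least $n+2$ zeros in $[1,R-1]$. Restricting $w/r$ to the intervals between consecutive zeros gives $n+1$ functions $f\in H$ with essentially disjoint supports and $\int V^Rf^2=\|f\|_H^2$. Thus $\kappa_n(V^R)\ge1$, and (20) gives
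$$\gamma D_n\le\gamma RD(V_*)=\pi n+O(\log n).$$
Together with (25), this proves (22). Hence
$$m_n=\frac{3\pi}{2\alpha^{3/2}}\,n+O(\log n),$$
and the formula for $\varepsilon_n=-2/m_n^2$ follows. ∎
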